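\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\def\A{{\mathbb{A}}}
\def\C{{\mathbb{C}}}
\def\bS{{\mathbb{S}}}
\def\cA{{\mathcal{A}}}
\def\cC{{\mathcal{C}}}
\def\cF{{\mathcal{F}}}
\def\cH{{\mathcal{H}}}
\def\cO{{\mathcal{O}}}
\def\cP{{\mathcal{P}}}
\def\cT{{\mathcal{T}}}
\def\H{{\rm H}}
\def\Ch{{\rm Ch}}
\def\ch{{\rm ch}}
\def\CS{{\rm CS}}
\def\Td{{\rm Td}}
\def\End{{\rm End}}
\def\Hom{{\rm Hom}}
\def\sTr{{\rm sTr}}
\def\tr{{\rm tr}}
\def\at{{\rm at}}
\def\db{{\bar\partial}}
\def\sv{{\sf v}}
\def\sn{{\sf n}}

\begin{document}

\title{The families Dolbeault index and Riemann--Roch for complex orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

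\begin{abstract}
We prove the Riemann--Roch--Grothendieck theorem in Bott--Chern cohomology for coherent sheaves and arbitrary holomorphic maps of compact complex orbifolds. Spectral cutoffs give a finite-rank model of the direct image. Its Chern character is computed by a local index theorem for a non-self-adjoint elliptic operator, which holds for every Hermitian metric.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper extends the Riemann--Roch--Grothendieck theorem for coherent analytic sheaves from compact complex manifolds to compact complex orbifolds, with no condition on the map.

For a compact complex orbifold $X$, the inertia orbifold $IX$ parameterizes pairs $(x,\gamma)$ with $\gamma$ in the isotropy group at $x$. Write $\H(IX)=\bigoplus_p \H^{p,p}_{\rm BC}(IX;\C)$ for its Bott--Chern cohomology. Ma, Tang, Tseng and Wei~\cite{MTTW} attach to each coherent sheaf $\cF$ on $X$ a class $\ch(\cF)\in\H(IX)$, and they prove a Riemann--Roch formula for embeddings. Their construction uses flat antiholomorphic superconnections in place of locally free resolutions, which need not exist. The Todd class in this setting is represented by
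\begin{equation}\label{eq:Todd}
\Td(X)=\det\nolimits_{T(IX)}\Big(\frac{R}{e^R-1}\Big)\,\det\nolimits_N\big(1-\gamma^{-1}e^{R}\big)^{-1},
\end{equation}
where $N$ is the normal bundle of $IX\to X$ and $R$ is the Chern curvature of a Hermitian metric. We absorb the powers of $2\pi i$ into integrals and pushforwards; see \S\ref{sec:orb}.

\begin{thm}\label{thm1}
Let $f\colon X\to Y$ be a holomorphic map of compact complex orbifolds, and let $\cF$ be a bounded complex of $\cO_X$-modules with coherent cohomology. Then
$$
\Td(Y)\,\ch(Rf_*\cF)=(If)_*\big(\Td(X)\,\ch(\cF)\big)\in \H(IY).
$$
\end{thm}

The orbifolds need not be K\"ahler, effective, or quotients of manifolds by finite groups. The map need not be projective or injective on isotropy groups, and its direct images need not be locally free. When $Y$ is a point we obtain Kawasaki's formula~\cite{Kaw} for all coherent sheaves.

The analytic content of Theorem~\ref{thm1} is the case of a projection. For manifolds without a special metric, that case is proved in~\cite{Bis13,BSW} by means of the hypoelliptic Laplacian. We show that elliptic operators suffice, provided that one gives up self-adjointness.

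\begin{thm}\label{thm2}
Let $X$ and $Y$ be compact complex orbifolds, $p\colon X\times Y\to Y$ the projection, and $E$ a finite-rank flat antiholomorphic superconnection on $X\times Y$. Any Hermitian metrics on $X$ and $E$ determine a superconnection on $p_*E$ with fiberwise elliptic curvature, compatible with the Dolbeault differential, whose rescaled Chern forms converge as $t\to0$. Furthermore,
$$
\ch(Rp_*E)=\int_{IX}\Td(X)\,\ch(E)\in\H(IY).
$$
\end{thm}

\subsection{Comparison with other work}
For compact complex manifolds, the Riemann--Roch--Grothendieck theorem in Hodge cohomology is due to O'Brian, Toledo and Tong~\cite{OTT}; Clausen and Scholze~\cite{CS} give another approach. Grivaux~\cite{Gri} and Wu~\cite{Wu} treat projective maps in rational Deligne and Bott--Chern cohomology. For arbitrary maps the Bott--Chern theorem is due to Bismut, Shen and Wei~\cite{BSW}, building on Bismut's theorem for submersions~\cite{Bis13}.

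For orbifolds, the formula has the shape found by To\"en~\cite{Toen} for algebraic Deligne--Mumford stacks, and K\"ahler fibrations were studied by Ma~\cite{Ma}. The closest results to ours are the embedding theorem of~\cite{MTTW} and Xu's theorem~\cite{Xu} for finite groups acting on compact complex manifolds. Orbifold Chern classes have recent applications to singular complex spaces~\cite{GP,IJZ}, and~\cite{IJZ} relies on the embedding theorem. To our knowledge Theorem~\ref{thm1} is new even after passing to de~Rham or Dolbeault cohomology. Our proof uses none of the Riemann--Roch theorems just listed.

We start from Berwick-Evans's description~\cite{BE} of the families index by spectral cutoffs, stable equivalences and concordances of superconnections, which extends work of Freed and Lott~\cite{FL}. Spectral truncations also appear in~\cite{BSW}, and the superconnection model for coherent sheaves is Block's~\cite{Blo}. Local index theory for a closed $3$-form is due to Bismut~\cite{Bis89}. The description of Bott--Chern classes by one Hodge filtration and a real structure comes from Deligne cohomology; see~\cite{Bur,Sch}. Deducing a Riemann--Roch formula from the class of the diagonal goes back to Toledo and Tong~\cite{TT}. The new points are the use of a \emph{complex} closed $3$-form to compute Bott--Chern classes for every Hermitian metric, and the treatment of the orbifold diagonal in \S\ref{sec:diag}.

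\section{The main idea from the families index}

\subsection{Spectral cutoffs}
The kernels of a family of Dirac operators $D$ usually jump in dimension. In~\cite{BE} the index is instead recorded by the finite-rank bundles $\cH^{<\lambda}$ spanned by eigenspaces of $D^2$ below $\lambda$, defined where $\lambda$ is not an eigenvalue. Two cutoffs differ by a summand on which $D$ is invertible, and such summands count as trivial. Characteristic forms of different representatives are then compared along concordances.

For the Dolbeault complex of a projection, the summands in question are contractible complexes. The cutoffs therefore glue to one finite-rank superconnection representing $Rp_*E$ (Proposition~\ref{prop:model}). Its Chern character can be computed on the infinite-rank bundle $p_*E$, and it remains to take a small-time limit.

\subsection{Changing the adjoint}
Let $\beta=\sum g_{a\bar b}\,dz^a\wedge d\bar z^b$ be the $2$-form of a Hermitian metric and $D$ the Riemannian spin$^c$ Dirac operator. Then
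$$
\db+\db^*=D+\tfrac14c(\db\beta-\partial\beta).
$$
Local index theory requires the $3$-form on the right to be closed, which means $\partial\db\beta=0$. Most complex manifolds carry no such metric.

The term $c(\db\beta)$ raises the Dolbeault degree and $c(\partial\beta)$ lowers it. If we reverse the sign of the second term, we get $D+\frac14c(d\beta)$. This operator still has $\db$ as its degree-raising part, and its $3$-form is exact. It is not self-adjoint, and its Chern forms have components of type $(a,b)$ with $a\ge b$. However, a concordance from a real form to a form with this property still determines a Bott--Chern class (Lemma~\ref{lem:BC}). This will prove Theorem~\ref{thm2}.

\subsection{The diagonal}
A general map is the composition of its graph and a projection, and the graph is pulled back from the diagonal of $Y$. In an orbifold chart the diagonal is a union of intersecting sheets, so it is not a closed embedding. We compute only the leading term of its Chern character. Theorem~\ref{thm2} shows that this Chern character defines an idempotent operator on $\H(IY)$, and the leading term shows that the operator is injective. It is therefore the identity.

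\section{Bott--Chern classes from concordances}

\subsection{Review of complex orbifolds}\label{sec:orb}
A \emph{complex orbifold} is a smooth separated complex analytic Deligne--Mumford stack. It is covered by charts $[U/G]$, where $G$ is a finite group acting linearly on a ball $U\subset\C^n$, possibly with a kernel. Sheaves, bundles and forms are compatible equivariant objects on the charts. Taking invariants is exact, so sheaves of modules over the smooth functions have no higher cohomology.

The inertia orbifold has charts $[\coprod_{\gamma\in G}U^\gamma/G]$. We have $I(X\times Y)=IX\times IY$, and a bundle pulled back to $IX$ has a tautological automorphism $\gamma$. Integration over $[U/G]$ means $|G|^{-1}\int_U$. \emph{In $\int_{IX}$, a component of complex dimension $d$ carries the additional factor $(2\pi i)^{-d}$.} The pushforward $(If)_*$ is the transpose of $(If)^*$ for these integrals. Multiplying forms of degree $2p$ by $(2\pi i)^{-p}$ recovers the usual conventions.

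A form of type $(a,b)$ has \emph{weight} $a-b$. Let $F$ be the space of forms whose components have weight $\ge0$, and let $\bar F$ be its conjugate. An odd form splits uniquely as $\nu=\nu_F+\nu_{\bar F}$. If $\chi$ is an even form with weight-zero component $\chi_0$, then
\begin{equation}\label{eq:ddbar}
d\big((d\chi)_F\big)=\db\partial\chi_0 .
\end{equation}
The space $\H(IX)$ consists of closed forms of weight zero modulo the image of $\db\partial$. For compact $X$ it is finite-dimensional and can also be computed with currents~\cite{Ang}. In particular the image of $\db\partial$ is closed, and $(If)_*$ is defined on $\H(IX)$.

Let ${\rm inv}$ be the involution $(x,\gamma)\mapsto(x,\gamma^{-1})$ of $IX$. For a $k$-form put
$$
\alpha^\dagger=(-1)^{k(k+1)/2}\,{\rm inv}^*\bar\alpha,
$$
and call $\alpha$ \emph{real} if $\alpha^\dagger=\alpha$. The operation $\dagger$ reverses products, exchanges $F$ and $\bar F$, and commutes with $\int_{IX}$. For odd $\nu$ and even $\chi$ we have $(d\nu)^\dagger=d\nu^\dagger$ and $(\partial\chi)^\dagger=-\db\chi^\dagger$.

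\subsection{Concordances}
\begin{defn}
A \emph{Bott--Chern concordance} is a closed even form $\tilde\alpha$ on $[0,1]\times IX$ whose restriction $\alpha_0$ at $0$ is real and whose restriction $\alpha_1$ at $1$ lies in $F$.
\end{defn}

\begin{lem}\label{lem:BC}
Let $\alpha\in F$ be closed and even, and let $\tau$ be an odd form with $\alpha-d\tau$ real. Then $\rho=\alpha-d\big((\tau-\tau^\dagger)_F\big)$ is closed, real and of weight zero. Its class $\langle\alpha,\tau\rangle\in\H(IX)$ has the following properties.
\begin{enumerate}
\item It is unchanged if a real or an exact form is added to $\tau$, or if $(d\varphi,\varphi)$ is added to $(\alpha,\tau)$ with $\varphi\in F$ odd.
\item For Bott--Chern concordances, the class $\langle\tilde\alpha\rangle:=\langle\alpha_1,\int_{[0,1]}\tilde\alpha\rangle$ is continuous in the $C^\infty$ topology. It is compatible with products, pullbacks, and integration over a factor of a product.
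\end{enumerate}
\end{lem}

\begin{proof}
Put $\nu=\tau-\tau^\dagger$. Then $d\nu=\alpha-\alpha^\dagger$ and $\nu_{\bar F}=-(\nu_F)^\dagger$. Hence $\rho=\alpha^\dagger+d\nu_{\bar F}=\rho^\dagger$ lies in $F\cap\bar F$. Part (1) follows from the formula for $\rho$ and~\eqref{eq:ddbar}.

In (2), only the statement about products needs an argument. With $u$ the coordinate on $[0,1]$, the form $\tilde\mu=\nu_F-\int_{[u,1]}\tilde\alpha$ satisfies
\begin{equation}\label{eq:mu}
\tilde\alpha=\rho+d\tilde\mu,\qquad \mu_0\ \text{real},\qquad \mu_1\in F.
\end{equation}
Conversely, if~\eqref{eq:mu} holds for some $\tilde\mu$ and some closed real $\rho$ of weight zero, then (1) gives $\langle\tilde\alpha\rangle=[\rho]$. For two concordances we have $\tilde\alpha\tilde\alpha'=\rho\rho'+d(\tilde\mu\tilde\alpha'+\rho\tilde\mu')$, which is again of the form~\eqref{eq:mu}.
\end{proof}

The next lemma is a variant of a known fact about maps of double complexes~\cite{Ste}.

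\begin{lem}\label{lem:detect}
Let $\cP$ be a $\C$-linear operator on the forms on $IX$ that preserves weights and commutes with $\partial$, $\db$ and $\dagger$. If $\cP$ is bijective on Dolbeault cohomology, then it is injective on $\H(IX)$.
\end{lem}

\begin{proof}
Let $\mathfrak F^j$ be the forms with weights $m\ge -j$, $m\equiv j$ mod $2$. Then $(\mathfrak F,d)$ is a complex in which $\mathfrak F^0$ and $\mathfrak F^{-1}$ are the even and odd parts of $F$. The filtration by $m+j$ is finite in each degree, and its graded pieces are Dolbeault complexes. So $\cP$ is bijective on the cohomology of $\mathfrak F$. For the same reason it is bijective on de~Rham cohomology.

It suffices to consider a real closed $\rho$ of weight zero with $\cP\rho=\db\partial\chi$, and we may take $\chi$ real of weight zero. Since $\cP\rho=d(\partial\chi)$, we have $\rho=d\varphi$ for some $\varphi\in\mathfrak F^{-1}$. After adding a closed element of $\mathfrak F^{-1}$ to $\varphi$, the form $\cP\varphi-\partial\chi$ is exact. Then $\varphi-\varphi^\dagger$ is closed, and $\cP(\varphi-\varphi^\dagger)$ differs from $\partial\chi+\db\chi=d\chi$ by an exact form. Hence $\varphi-\varphi^\dagger=d\chi'$ for some $\chi'$. Now $\varphi=(d\chi')_F$, and $\rho=\db\partial\chi'_0$ by~\eqref{eq:ddbar}.
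\end{proof}

\section{Dolbeault modules and their Chern characters}

\subsection{Review of antiholomorphic superconnections}
Let $\cC$ be the sheaf of smooth functions on a complex orbifold $Y$, and $\cA^{a,b}$ the sheaf of $(a,b)$-forms.

\begin{defn}
A \emph{Dolbeault module} is a sheaf $M=\cA^{0,*}\otimes_\cC M^\bullet$, where $M^\bullet$ is a bounded graded $\cC$-module, with an operator $A''$ of total degree one that squares to zero and obeys the Leibniz rule for $\db$. Write $A''=\sum v_k$, where $v_k$ raises the form degree by $k$. The module is \emph{finite} if $M^\bullet$ is a finite-rank graded vector bundle. It is \emph{perfect} if, on small charts, $(M^\bullet,v_0)$ receives a quasi-isomorphism from a bounded complex of free $\cC$-modules of finite rank.
\end{defn}

Finite modules are the flat antiholomorphic superconnections of Theorem~\ref{thm2}. A \emph{morphism} is an $\cA^{0,*}$-linear map of degree zero commuting with $A''$. We use the following result of Block~\cite{Blo}; see \cite[\S\S5--6]{BSW}, and~\cite{MTTW} for orbifolds.

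\begin{thm}\label{thm:Block}
On small charts, a finite module is isomorphic to the Dolbeault complex of a bounded complex of holomorphic vector bundles. Consequently:
\begin{enumerate}
\item its cohomology sheaves are coherent;
\item homotopy classes of morphisms between finite modules are the morphisms in the derived category of $\cO_Y$-modules;
\item such a morphism is a quasi-isomorphism exactly when $v_0$ is fiberwise exact on its cone;
\item tensor products and pullbacks of finite modules represent the derived functors.
\end{enumerate}
\end{thm}

\subsection{Finite models from spectral cutoffs}
A \emph{finite model} of $M$ is a morphism $\psi\colon V\to M$ from a finite module whose cone has acyclic $v_0$. Filtering by form degree shows that $\psi$ is a quasi-isomorphism. The same filtration shows that $\Hom(V',{\rm Cone}(\psi))$ is acyclic for any finite $V'$. Hence any two finite models of $M$ are homotopy equivalent, whether or not $Y$ is compact.

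\begin{ex}\label{ex:coherent}
Let $\cF$ be a bounded complex with coherent cohomology. Since $\cC$ is flat over $\cO$~\cite{Mal}, the module $\cA^{0,*}\otimes_\cO\cF$ is perfect and quasi-isomorphic to $\cF$.
\end{ex}

\begin{ex}\label{ex:push}
Let $X$ be compact and $E$ a finite module on $X\times Y$. Put $\bS=\Lambda^{0,*}T^*X$. Then $p_*E$ is a Dolbeault module representing $Rp_*E$, whose underlying graded bundle $\cH$ has fibers $C^\infty(X;\bS\otimes E_y)$. Its differential $v_0$ is a family of elliptic complexes.

Choose metrics and let $L=(v_0+v_0^*)^2$. On the open set $U_\lambda\subset Y$ where $\lambda>0$ is not an eigenvalue of $L$, the eigenspaces below $\lambda$ form a finite-rank subcomplex $\cH^{<\lambda}$ \cite[Proposition~9.10]{BGV}. Its orthogonal complement is contracted by $v_0^*L^{-1}$. The sets $U_\lambda$ cover $Y$, so $p_*E$ is perfect.
\end{ex}

The two steps of the following proof adapt arguments of~\cite[Expos\'e~II]{SGA6} and~\cite{Blo}.

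\begin{prop}\label{prop:model}
A perfect module $M$ on a compact complex orbifold has a finite model. If $M=p_*E$, then $v_0$ is fiberwise exact on the cone.
\end{prop}

\begin{proof}
We first construct a complex of vector bundles $V^\bullet$ and a quasi-isomorphism to $M^\bullet$, by descending induction. By compactness the local free complexes all lie in degrees $\ge m$ for some $m$. Suppose that $V^\bullet$ has been defined in degrees $>j$, with $j\ge m$, and that the cone $C^\bullet$ is acyclic in degrees $>j$. Since $C^\bullet$ is perfect, its cohomology sheaf in degree $j$ is locally finitely generated.

By Pardon's theorem~\cite{Par}, there is a smooth vector bundle $W$ whose fibers are nonzero multiples of the regular representations of the isotropy groups. Near any point, finitely many local generators give a map from a sum of copies of $W$ to the $j$-cocycles that is onto in cohomology. Multiply by cutoff functions and take a finite direct sum. This gives a bundle $V^j$ whose addition kills the cohomology in degree $j$.

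When $j=m$ we proceed differently. Locally $C^\bullet$ is now quasi-isomorphic to a bounded free complex in degrees $\ge m$ that is exact above degree $m$. Its only cohomology sheaf is therefore a vector bundle. We take this bundle as $V^m$ and lift it to the cocycles by a partition of unity. The resulting cone $C^\bullet=M^\bullet\oplus V^\bullet[1]$ is acyclic.

Next we extend the differential $v_0$ of $C^\bullet$ to a Dolbeault differential that agrees with $A''$ on $M$. A $(0,1)$-connection on $V$ gives an extension $B$ for which $B^2$ has no part of form degree zero. Suppose that the lowest part $\Omega_k$ of $B^2$ has form degree $k\ge1$. It vanishes on $M$, and $[B,B^2]=0$ gives $[v_0,\Omega_k]=0$. The complex of $(0,k)$-forms with values in $\Hom(V^\bullet[1],C^\bullet)$ is acyclic. So $\Omega_k=-[v_0,b_k]$ for some $b_k$ vanishing on $M$, and $(B+b_k)^2$ starts in form degree $k+1$. After finitely many steps $B^2=0$, and $B$ is the cone of a finite model.

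Finally let $M=p_*E$. Over $U_\lambda$ the cone is fiberwise homotopy equivalent to the cone of a map $V^\bullet\to\cH^{<\lambda}$. This is a bounded acyclic complex of vector bundles, so it splits and is fiberwise exact.
\end{proof}

\subsection{Chern forms of superconnections}\label{sec:chern}
From now on $X$ and $Y$ are compact, and $X$ has a Hermitian metric with underlying Riemannian metric $g$. The Clifford action on $\bS$ is
$$
c(d\bar z^a)=d\bar z^a\wedge{},\qquad c(dz^a)=-2g^{a\bar b}\iota_{\bar b},
$$
and we metrize $\bS$ so that real covectors act by skew-adjoint operators. Metrics on graded bundles make the graded pieces orthogonal. Let $\nabla^E$ be the unitary connection on $E$ with $(0,1)$-part $v_1$.

We work with finite modules, with modules $p_*E$, and with cones of morphisms from the former to either kind. The underlying bundle is then $\cH\oplus V$, where either summand may be absent. A superconnection on it is \emph{admissible} if it has the form
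$$
a\db_X+b\db_X^*+\nabla+Q .
$$
Here $a,b$ are positive functions on the base, $\db_X$ is the fiberwise operator defined by $v_1$, and $\nabla$ is the sum of the connection induced by $\nabla^E$ and a connection on $V$. The term $Q$ is a form with values in sums of endomorphisms of $\bS\otimes E$ and smoothing operators on $\cH\oplus V$. We allow the base to be the product of $Y$ with a parameter space. Admissible superconnections form a convex set.

Extend the adjoint $\dagger$ from operators to operator-valued forms by reversing products and setting $\xi^\dagger=-\bar\xi$ on $1$-forms. Unitary connections are self-adjoint. The \emph{Chern form} of an admissible superconnection is the closed form
$$
\Ch(\A)=\sTr\big(\gamma e^{-\A^2}\big)
$$
on $IY$. It is real when $\A$ is self-adjoint. Let $\CS(\A_0,\A_1)$ be the integral over $[0,1]$ of the Chern form of the linear path, and put $\A_t=\sum_k t^{(1-k)/2}\A_{[k]}$, where $k$ is the form degree.

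We use three standard facts; see \cite[Chapters~2 and~9]{BGV}, \cite[\S7]{FL}, and~\cite{Ma} for orbifold fibers.
\begin{itemize}
\item The heat kernels exist, are smooth in parameters, and have the usual local asymptotic expansions. This does not require self-adjointness.
\item Modulo exact forms, $\CS$ is additive and can be computed from any admissible superconnection over $[0,1]\times Y$ with the given ends. This is Stokes' theorem.
\item If $\A$ is self-adjoint and $\A_{[0]}$ is invertible, then $\Ch(\A_t)\to0$ in $C^\infty$ as $t\to\infty$.
\end{itemize}

Give an $(a,b)$-form with values in operators of degree $j$ the weight $a-b-j$. Then $A''$ has weight $-1$ and the $(1,0)$-part of a degree-preserving connection has weight $1$.

\begin{defn}
An admissible superconnection $\A$ is \emph{compatible} with $A''$ if all components of $\A-A''$ have weight $\ge1$. Whenever $\Ch(\A)\in F$, define
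$$
[\A]=\langle\Ch(\A),\CS(\A^0,\A)\rangle\in\H(IY),
$$
where $\A^0$ is any self-adjoint admissible superconnection.
\end{defn}

By Lemma~\ref{lem:BC}(1), the choice of $\A^0$ does not matter. For the same reason, $[\A]=[\A']$ whenever $\CS(\A,\A')$ lies in $F$ modulo exact forms.

\begin{lem}\label{lem:chern}
Let $M$ be one of the modules above, with a metric.
\begin{enumerate}
\item If $\A$ is compatible, then $\Ch(\A_t)\in F$, and $[\A_t]$ is independent of $\A$ and of $t>0$. We denote this class by $\ch(M)$.
\item For a morphism $\psi\colon V\to M$ with $V$ finite, $\ch({\rm Cone}(\psi))=\ch(M)-\ch(V)$.
\item If $v_0$ is fiberwise exact, then $\ch(M)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $(A'')^2=0$, the operator $\A^2$ does not lower weights, and neither does $e^{-\A^2}$. The super trace vanishes on operators of nonzero degree, so $\Ch(\A)\in F$. For compatible $\A$ and $\A'$ the same reasoning applies to
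$$
\CS(\A,\A')=-\int_0^1\sTr\big(\gamma(\A'-\A)e^{-((1-s)\A+s\A')^2}\big)\,ds ,
$$
so $[\A]=[\A']$. Let $\sn$ be the degree operator. Then $t^{-\sn/2}\A_t\,t^{\sn/2}$ is compatible with $A''$. Conjugating $\A_t+ds\,\partial_s$ by $t^{-s\sn/2}$ does not change its Chern form, which has no $ds$-component. Hence this conjugation has exact Chern--Simons form, and $[\A_t]=[\A]$.

(2) Take compatible superconnections on the two summands and add $s\psi$. For $s=1$ the result is compatible with the cone. The path is triangular with constant diagonal, so its Chern--Simons form vanishes.

(3) The superconnection $\A=A''+(A'')^\dagger$ is compatible and self-adjoint, so $\Ch(\A_t)$ itself represents $\ch(M)$. Its part $v_0+v_0^*$ is invertible. Let $t\to\infty$.
\end{proof}

For finite $V$ the class $\ch(V)$ is represented by $\Ch(A''+(A'')^\dagger)$, so it is the Chern character of~\cite{BSW,MTTW}. By Lemma~\ref{lem:chern} and Theorem~\ref{thm:Block}, it depends only on the isomorphism class of $V$ in the derived category. It is multiplicative and commutes with pullbacks. Example~\ref{ex:coherent} and Proposition~\ref{prop:model} then define $\ch(\cF)$ for all $\cF$. Applying parts (2) and (3) to a finite model of $p_*E$ gives
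\begin{equation}\label{eq:analytic}
\ch(Rp_*E)=\ch(p_*E),
\end{equation}
where the right side is computed from heat kernels on $X$.

\section{The local index theorem}

\subsection{A Dirac operator with closed torsion}
Let $D$ be the Dirac operator on $\bS\otimes E$ defined by the Levi-Civita connection $\nabla^{\rm LC}$, the Chern connection on $\det TX$, and $\nabla^E$. Extend $c$ to forms by antisymmetrization. On $(0,k)$-forms it is exterior multiplication. Recall that $\beta=\sum g_{a\bar b}\,dz^a\wedge d\bar z^b$, and define a connection on $T_\C X$ by
$$
g(\nabla^-_{Z_1}Z_2,Z_3)=g(\nabla^{\rm LC}_{Z_1}Z_2,Z_3)-\tfrac12\,d\beta(Z_1,Z_2,Z_3).
$$

\begin{lem}\label{lem:Dolb}
The connection $\nabla^-$ has the same $(0,1)$-part as the Chern connection $\nabla^{\rm Ch}$ on $T_\C X$. The operator $D+\frac14c(d\beta)$ is the sum of $\db_X$ and terms of negative degree.
\end{lem}

\begin{proof}
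Let capital indices range over both $a$ and $\bar a$, and write $\Gamma_{ABC}=g(\nabla_A\partial_B,\partial_C)$. Put $h=\frac12(g+\beta)$, whose only nonzero components are $h_{a\bar b}=g_{a\bar b}$. The Koszul formula gives
$$
\Gamma^-_{ABC}=\partial_Ah_{CB}+\partial_Bh_{AC}-\partial_Ch_{AB}.
$$
For $A=\bar a$, the only nonzero components are $\Gamma^-_{\bar a\bar bc}=\partial_{\bar a}g_{c\bar b}$. These are the components of the Chern connection, which proves the first claim. We also find
$$
q_{a\bar b\bar c}:=\Gamma^-_{a\bar b\bar c}=\partial_{\bar b}g_{a\bar c}-\partial_{\bar c}g_{a\bar b}=-(d\beta)_{a\bar b\bar c}.
$$

Write $c^A=c(dz^A)$ and $D^{\rm Ch}=c^A\nabla^{\rm Ch}_A$. We have $D=D^{\rm Ch}+\frac14(\Gamma^{\rm LC}-\Gamma^{\rm Ch})_{ABC}\,c^Ac^Bc^C$ and $\Gamma^{\rm LC}=\Gamma^-+\frac12d\beta$. Hence
$$
D+\tfrac14c(d\beta)=D^{\rm Ch}+c(d\beta)+\tfrac14(\Gamma^--\Gamma^{\rm Ch})_{aBC}\,c^ac^Bc^C .
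$$
The parts of positive degree in the three terms on the right are, respectively,
$$
\db_X-g^{a\bar d}(\partial_{\bar b}g_{a\bar c})\,c^{\bar b}c^{\bar c}\iota_{\bar d},\qquad
-\tfrac14q_{a\bar b\bar c}\big(c^ac^{\bar b}c^{\bar c}+c^{\bar b}c^{\bar c}c^a\big),\qquad
\tfrac14q_{a\bar b\bar c}\,c^ac^{\bar b}c^{\bar c}.
$$
Since $c^a=-2g^{a\bar d}\iota_{\bar d}$, their sum is $\db_X$.
\end{proof}

Let $B=[0,1]\times Y$, with coordinate $u$ on the first factor. Extend $c$ to forms on $X\times B$ by letting forms on $B$ act by exterior multiplication. Set
\begin{equation}\label{eq:Atilde}
\theta=\tfrac14\,d(u\beta),\qquad \sv=u\sum_{k\ne1}v_k,\qquad \tilde\A=D+\nabla_B+c(\theta)+c(\sv),
\end{equation}
where $v_k$ are the components of the differential of $E$, and $\nabla_B$ is the part of $\nabla^E$ along $B$. This is an admissible superconnection over $B$. At $u=0$ it is self-adjoint. At $u=1$ it is compatible with the differential of $p_*E$, by Lemma~\ref{lem:Dolb}. So $\Ch(\tilde\A_t)$ is a Bott--Chern concordance, and Lemma~\ref{lem:chern}(1) gives
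\begin{equation}\label{eq:allt}
\ch(p_*E)=\langle\Ch(\tilde\A_t)\rangle\qquad\text{for all }t>0.
\end{equation}

\subsection{A Lichnerowicz formula}
Fix a point of $B$ and let $\Lambda$ be the exterior algebra of its cotangent space. The curvature $\tilde\A^2$ is a differential operator on the bundle $\Lambda\otimes\bS\otimes E$ over $X$.

We filter the $\Lambda$-linear endomorphisms of this bundle by \emph{order}. If $\alpha$ is a $k$-form on $X\times B$ with values in $\End^j(E)$, then $c(\alpha)$ has order $\le k+j$. The associated graded algebra is the algebra of $\End(E)$-valued forms, and $\sigma_r$ denotes the symbol in order $r$. Counting the degree $j$ ensures that $c(\sv)$ has order $\le 1$. The filtration is preserved by the connection
$$
\hat\nabla_i=\nabla_i+c(\iota_i\theta),
$$
where $e_i$ is an orthonormal frame of $TX$ and $\nabla$ is the connection used to define $D$. Indeed, taking the commutator with $c(\iota_i\theta)$ does not raise the order.

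Put $\theta_{ij}=\iota_j\iota_i\theta$. Define a connection on $T_\C X$ over $[0,1]\times X$ by
$$
g(\nabla^\theta e_i,e_j)=g(\nabla^{\rm LC}e_i,e_j)-2\theta_{ij},
$$
and let $R^\theta$ be its curvature. It restricts to $\nabla^{\rm LC}$ at $u=0$ and to $\nabla^-$ at $u=1$. The following is a version of the identities in~\cite{Bis89}. Let $\hat\nabla^2$ denote the trace of the second covariant derivative.

\begin{lem}\label{lem:Lich}
Modulo endomorphisms of order $\le0$,
$$
\tilde\A^2=-\hat\nabla^2-2\sum_ic(\iota_i\sv)\hat\nabla_i+c\big((\nabla^E+\sv)^2+\tfrac12\tr R\big),
$$
where $R$ is the Chern curvature of $TX$. The curvature $K_{ij}$ of $\hat\nabla$ has order $\le2$, and $\sigma_2(K_{ij})=\frac12g(R^\theta e_i,e_j)$.
\end{lem}

\begin{proof}
We compute at the center of a normal frame and sum over repeated indices. For $\End(E)$-valued forms $\alpha,\alpha'$, with $|\alpha|$ the total parity,
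\begin{align*}
c(\alpha)c(\alpha')&=c(\alpha\alpha')+(-1)^{|\alpha|}c(\iota_i\alpha\,\iota_i\alpha')+(\text{two or more contractions}),\\
[D+\nabla_B,c(\alpha)]&=c(\nabla\alpha)-c(\iota_i\nabla_i\alpha)-2c(\iota_i\alpha)\nabla_i .
\end{align*}
Each contraction lowers the order by two. The usual Lichnerowicz formula says that $(D+\nabla_B)^2$ equals $-\nabla_i\nabla_i+c((\nabla^E)^2+\frac12\tr R)$ plus a function.

The second identity shows that
$$
-\nabla_i\nabla_i+[D+\nabla_B,c(\theta)]+c(\theta)^2=-\hat\nabla^2+c(d\theta)+c(\theta)^2+c(\iota_i\theta)^2 .
$$
Here $d\theta=0$. In $c(\theta)^2+c(\iota_i\theta)^2$ the terms of order $4$ cancel by the first identity. The terms of order $2$ are squares of $1$-forms, so they vanish. Only a function remains.

Modulo order zero, we also have $c(\sv)^2=c(\sv^2)$ and
$$
[D+\nabla_B+c(\theta),c(\sv)]=c(\nabla\sv)-2c(\iota_i\sv)\nabla_i-2c(\iota_i\sv\,\iota_i\theta)=c(\nabla\sv)-2c(\iota_i\sv)\hat\nabla_i .
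$$
Adding these terms gives the formula for $\tilde\A^2$.

For the curvature, the first identity and the symmetry of the Riemann tensor give
$$
\sigma_2(K_{ij})=\tfrac12g(R^{\rm LC}e_i,e_j)+\iota_j\nabla_i\theta-\iota_i\nabla_j\theta+2\theta_{ik}\wedge\theta_{jk}.
$$
The equation $\iota_j\iota_id\theta=0$ says that $\iota_j\nabla_i\theta-\iota_i\nabla_j\theta=-d\theta_{ij}$. On the other hand, $g(R^\theta e_i,e_j)=g(R^{\rm LC}e_i,e_j)-2d\theta_{ij}+4\theta_{ik}\wedge\theta_{jk}$.
\end{proof}

\subsection{The small-time limit}
Consider a connection $\nabla'$ on $T_\C X$ with curvature $R'$. Over $IX$ it commutes with $\gamma$ and preserves the splitting $T_\C IX\oplus N_\C$. Define
$$
\cT(\nabla')=\frac{e^{-\tr R/2}}{\det_N(1-\gamma^{-1})}\,
\det\nolimits^{1/2}_{T_\C IX}\Big(\frac{R'/2}{\sinh(R'/2)}\Big)\,
\det\nolimits^{1/2}_{N_\C}\Big(\frac{1-\gamma}{1-\gamma e^{-R'}}\Big),
$$
where the square roots are the power series with constant term $1$. Writing $N_\C=N\oplus N^*$, and similarly for $T_\C IX$, shows that $\cT(\nabla^{\rm Ch})$ is the Todd form~\eqref{eq:Todd}.

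\begin{prop}\label{prop:local}
In the $C^\infty$ topology on $[0,1]\times IY$,
$$
\lim_{t\to0}\Ch(\tilde\A_t)=\int_{IX}\cT(\nabla^\theta)\wedge\Ch(\nabla^E+\sv).
$$
\end{prop}

\begin{proof}
We use Getzler's rescaling~\cite{Get} at fixed points, as in~\cite{LYZ}. The base is now $[0,1]\times IY$, and all expansions below can be differentiated in it. Let $k_t$ be the heat kernel of $\tilde\A^2$ on a chart $[U/G]$ of $X$, where $U\subset\C^n$. Up to $O(t^\infty)$, the form $\sTr(\gamma e^{-t\tilde\A^2})$ is a sum over charts of
\begin{equation}\label{eq:localize}
\frac1{|G|}\sum_{\gamma\in G}\int_U\phi(x)\,\sTr\big(\gamma\,k_t(\gamma^{-1}x,x)\big)\,dx ,
\end{equation}
where $\phi$ comes from a partition of unity. On $E$, the element $\gamma$ is understood to be composed with the tautological automorphism from $IY$. We obtain $\Ch(\tilde\A_t)$ by multiplying the part of degree $\ell$ on the base by $t^{-\ell/2}$. Only a neighborhood of $U^\gamma$ contributes to the integral. Let $d=\dim_\C U^\gamma$.

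Fix $x_0\in U^\gamma$. Use normal coordinates at $x_0$, and trivialize $\Lambda\otimes\bS\otimes E$ by radial parallel transport for $\hat\nabla$. This trivialization preserves orders and super traces, and in it $\gamma$ acts by its value at $x_0$. The connection form of $\hat\nabla$ is $\frac12\sum_j x^jK_{ji}(x_0)+O(|x|^2)$. Its Taylor coefficients are linear in those of the curvature, so they have order $\le2$.

Substitute $x=\sqrt t\,\xi$ and expand $t\tilde\A^2\sim\sum_{r\ge0}t^{r/2}Q_r$. Then $Q_0$ is the flat Laplacian. By Lemma~\ref{lem:Lich}, the coefficients of $Q_r$ have order $\le r$, and
\begin{equation}\label{eq:model}
\sum_r\sigma_r(Q_r)=-\sum_i\Big(\partial_i-\tfrac14\sum_jg(R^\theta e_i,e_j)\xi^j\Big)^2+(\nabla^E+\sv)^2+\tfrac12\tr R,
\end{equation}
with curvatures evaluated at $x_0$. The term $c(\iota_i\sv)\hat\nabla_i$ does not appear, because its coefficient has order $\le0$ and carries an extra factor $\sqrt t$.

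The heat kernel expansion \cite[Theorem~2.30]{BGV} gives
$$
k_t(\sqrt t\,\xi,\sqrt t\,\xi')\sim t^{-n}\sum_{r\ge0}t^{r/2}J_r(\xi,\xi').
$$
Each $J_r$ is a polynomial times $e^{-|\xi-\xi'|^2/4}$, and the remainders have Gaussian decay in $\xi-\xi'$ with polynomial growth in $\xi$. Taking kernels with respect to Lebesgue measure, Duhamel's formula expresses $J_r$ through $e^{-sQ_0}$ and products of operators $Q_{r_1},\dots,Q_{r_k}$ with $r_1+\dots+r_k=r$. So $J_r$ has order $\le r$, and $\sum_r\sigma_r(J_r)$ is the heat kernel of~\eqref{eq:model} at time one.

We integrate~\eqref{eq:localize} first over the normal space at $x_0$. There $|\gamma^{-1}\xi-\xi|$ is comparable to $|\xi|$, so the expansion can be integrated term by term. In base degree $\ell$, the term $J_r$ contributes with the factor $t^{(r-2d-\ell)/2}$. Nonconstant Taylor terms of $\phi$ and of the volume density are scalar and carry further powers of $\sqrt t$.

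On $\bS$, the element $\gamma$ acts through the Clifford algebra of the normal space. Hence $\sTr(\gamma\,c(\alpha))$ sees only the components of $\alpha$ that lie in $\End^0(E)$ and contain all $2d$ covectors tangent to $U^\gamma$. Its part of base degree $\ell$ therefore vanishes in orders below $2d+\ell$. In order $2d+\ell$ it is
$$
(-2i)^d\det\nolimits_N(1-\gamma)
$$
times the top coefficient along $U^\gamma$ of $\sTr_E(\gamma\alpha)$. So the limit exists, and it is computed by~\eqref{eq:model} with all forms pulled back to the product of $U^\gamma$ and the base.

After this pullback $R^\theta$ commutes with $\gamma$. Let $e(\xi,\xi')$ be the heat kernel at time one of the first term in~\eqref{eq:model}. Mehler's formula gives
$$
\int_Ne(\gamma^{-1}\xi,\xi)\,d\xi=\frac{(4\pi)^{-d}}{\det_{N_\C}(1-\gamma)}\,
\det\nolimits^{1/2}_{T_\C IX}\Big(\frac{R^\theta/2}{\sinh(R^\theta/2)}\Big)\,
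\det\nolimits^{1/2}_{N_\C}\Big(\frac{1-\gamma}{1-\gamma e^{-R^\theta}}\Big).
$$
This is the Gaussian integral of the classical fixed point formula~\cite{LYZ}. It is an identity of power series in a skew matrix commuting with $\gamma$, so it also holds when the entries are complex $2$-forms. The remaining terms of~\eqref{eq:model} commute with the first and contribute their exponential. The constants combine to $(2\pi i)^{-d}\det_N(1-\gamma^{-1})^{-1}$. Summing over $\gamma$ and over charts gives the stated integral.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
The required superconnection is the restriction of~\eqref{eq:Atilde} to $u=1$. Its Chern forms converge by Proposition~\ref{prop:local}.

The form $\Ch(\nabla^E+\sv)$ is a Bott--Chern concordance on $I(X\times Y)$ with class $\ch(E)$, since it joins a unitary connection to a compatible superconnection. We claim that $\cT(\nabla^\theta)$ is a Bott--Chern concordance with class $\Td(X)$.

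The form $\cT$ is real for real metric connections, including families of them. It lies in $F$ for connections with the same $(0,1)$-part as $\nabla^{\rm Ch}$, because their curvature has no $(0,2)$-part. By Lemma~\ref{lem:Dolb}, $\cT(\nabla^\theta)$ is therefore a Bott--Chern concordance. Modulo exact forms, $\int_{[0,1]}\cT(\nabla^\theta)$ is the sum of the transgressions along the linear paths from $\nabla^{\rm LC}$ to $\nabla^{\rm Ch}$ and from $\nabla^{\rm Ch}$ to $\nabla^-$. The first is real. The second lies in $F$, since $\nabla^--\nabla^{\rm Ch}$ has type $(1,0)$. Lemma~\ref{lem:BC}(1) now gives $\langle\cT(\nabla^\theta)\rangle=\langle\cT(\nabla^{\rm Ch}),0\rangle=\Td(X)$.

Combining~\eqref{eq:analytic}, \eqref{eq:allt}, Proposition~\ref{prop:local} and Lemma~\ref{lem:BC}(2), we obtain
$$
\ch(Rp_*E)=\lim_{t\to0}\langle\Ch(\tilde\A_t)\rangle=\int_{IX}\Td(X)\,\ch(E).\qedhere
$$
\end{proof}

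\section{The Chern character of the diagonal}\label{sec:diag}

The diagonal $\Delta\colon Y\to Y\times Y$ is finite and representable, so $\cO_\Delta:=\Delta_*\cO_Y$ is coherent. Choose a real closed form $k$ of weight zero on $IY\times IY$ representing $\ch(\cO_\Delta)$. Define an operator on forms and currents on $IY$ by
\begin{equation}\label{eq:P}
\cP\alpha=\Td(Y)\wedge\int_{y\in IY}\alpha(y)\wedge k(y,\cdot).
\end{equation}
It preserves weights and commutes with $\partial$, $\db$ and $\dagger$. Our goal is to show that it induces the identity on $\H(IY)$.

\subsection{The leading term in Dolbeault cohomology}
Let $E$ be a finite model of $\cA^{0,*}\otimes_\cO\cO_\Delta$, and let $\nabla'$ be the $(1,0)$-part of a degree-preserving connection on it. The \emph{Atiyah cocycle} is $\at=[A'',\nabla']$. The superconnection $A''+\nabla'$ is compatible, and the weight-zero part of its Chern form is $\sTr(\gamma e^{-\at})$. This Chern form differs from $k$ by $d\varphi$ with $\varphi\in F$ odd. So $k$ and $\sTr(\gamma e^{-\at})$ have the same Dolbeault class.

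\begin{prop}\label{prop:leading}
The operator $\cP$ is bijective on the Dolbeault cohomology of $IY$.
\end{prop}

\begin{proof}
Let $Z_1,Z_2$ be components of $IY$ of dimensions $d_1,d_2$, and put $Z=Z_1\times Z_2$. Let $\Sigma\subset Z$ be the set of pairs lying over the same point of the underlying space of $Y$. It is an analytic subset of codimension at least $d:=\max(d_1,d_2)$, and $v_0$ is exact on $E$ away from $\Sigma$.

\emph{Classes with supports.} The complex of sheaves $\mathcal K_p=\cA^{p,*}\otimes\End(E)$ on $Z$, with differential $[A'',\cdot\,]$, is acyclic away from $\Sigma$. So its hypercohomology agrees with its hypercohomology with supports in $\Sigma$. The class of $\at^p$ is independent of $\nabla'$. Its image under the chain map $\sTr(\gamma\,\cdot\,)\colon\mathcal K_p\to\cA^{p,*}$ is a class
$$
a_p\in \H^p_\Sigma(Z,\Omega^p)
$$
lifting the Dolbeault class of $\sTr(\gamma\,\at^p)$.

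This construction commutes with restriction to open subsets. It is also invariant under a homotopy equivalence $\psi\colon E\to E'$ with homotopy inverse $\psi'$. Indeed, $\at^p$ is cohomologous to $\psi'(\at')^p\psi$, the super trace is cyclic, and $(\at')^p\psi\psi'$ is cohomologous to $(\at')^p$. These identities hold in complexes that are acyclic away from $\Sigma$, so they hold with supports.

For a locally free sheaf, the local cohomology sheaves along an analytic set of codimension at least $d$ vanish in degrees below $d$ \cite[Chapter~II, \S3]{BS}. Hence $a_p=0$ for $p<d$, and $a_d$ is determined by its restrictions to small open sets.

\emph{The local computation.} Suppose that $d_1=d_2=d$. On a chart $[U/G]\times[U/G]$ with coordinates $(x,x')$, the sheaf $\cO_\Delta$ is the direct sum over $s\in G$ of the structure sheaves of the graphs $x'=sx$. The sum of their Koszul complexes is $G\times G$-equivariant and gives a second finite model on this chart. We may use it to compute $a_d$.

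Restrict to $U^{\gamma_1}\times U^{\gamma_2}$. The automorphism $\gamma=(\gamma_1,\gamma_2)$ sends the summand indexed by $s$ to the one indexed by $\gamma_2s\gamma_1^{-1}$. For the trivial connection the Atiyah cocycle is block diagonal. So only the summands with $\gamma_2=s\gamma_1s^{-1}$ contribute.

Such a summand is $K\otimes\Lambda^\bullet N^*$. Here $K$ is the Koszul complex of the graph of $s\colon U^{\gamma_1}\to U^{\gamma_2}$, on which $\gamma$ acts trivially. The second factor has zero differential and contributes $\det_N(1-\gamma_2^{-1})\ne0$. The class $a_d$ of $K$ is a nonzero multiple of the fundamental class of the graph, with a constant depending only on $d$~\cite{ALJ}. To see this, write $K$ as a product of $d$ complexes $\cO\xrightarrow{z}\cO$. For one factor, contracting the complex on $z\ne0$ gives the class of $\pm dz/z$. The product of these $d$ classes is the fundamental class, up to a nonzero constant.

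The graphs with $\gamma_2=s\gamma_1s^{-1}$ are exactly the local sheets of the diagonal of $IY$. Therefore $a_d$ is the class of the current obtained by pushing forward along this diagonal a locally constant, nowhere vanishing function on $IY$. In particular it is zero when $Z_1\ne Z_2$.

\emph{Conclusion.} Give a Dolbeault class of type $(a,b)$ on a component of dimension $e$ the \emph{level} $a+b-e$. The $(p,p)$-component of $k$ on $Z_1\times Z_2$ changes the level by $2p-d_1-d_2$. It acts by zero unless $p\ge\max(d_1,d_2)$. So it raises the level, except when $p=d_1=d_2$. By the local computation, these exceptional components together act as multiplication by a nowhere vanishing locally constant function. The $0$-form part of $\Td(Y)$ is also such a function, and its other components raise the level. Thus $\cP$ is triangular with invertible diagonal.
\end{proof}

\subsection{The Riemann--Roch formula}
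For a holomorphic map $f\colon X\to Y$, let $\Gamma\colon X\to X\times Y$ be its graph. In charts, $f\times1$ is transverse to every sheet of the diagonal, so $L(f\times1)^*\cO_\Delta=\Gamma_*\cO_X$. The projection formula for the finite map $\Gamma$ then gives
\begin{equation}\label{eq:kernel}
Rf_*\cF=Rp_*\big(p_X^*\cF\otimes^LL(f\times1)^*\cO_\Delta\big),
\end{equation}
where $p_X$ is the projection to $X$.

\begin{prop}\label{prop:identity}
The operator $\cP$ induces the identity on $\H(IY)$.
\end{prop}

\begin{proof}
On $Y\times Y\times Y$, the same base change and projection formulas give
$$
Rp_{13*}\big(p_{12}^*\cO_\Delta\otimes^Lp_{23}^*\cO_\Delta\big)=\cO_\Delta .
$$
Apply Theorem~\ref{thm2} to the projection that forgets the middle factor. We find
$$
\int_{y_2\in IY}k(y_1,y_2)\,\Td(Y)(y_2)\,k(y_2,y_3)=k(y_1,y_3)\in\H(IY\times IY).
$$
Hence $\cP^2=\cP$ on $\H(IY)$. By Proposition~\ref{prop:leading} and Lemma~\ref{lem:detect}, $\cP$ is injective on $\H(IY)$. An injective idempotent is the identity.
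\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Apply Theorem~\ref{thm2} to a finite model of the tensor product in~\eqref{eq:kernel}. Since $\ch$ is multiplicative and commutes with pullbacks,
$$
\ch(Rf_*\cF)=\int_{IX}\Td(X)\,\ch(\cF)\,(If\times1)^*k=\int_{y\in IY}\alpha(y)\wedge k(y,\cdot),
$$
where $\alpha$ is the current $(If)_*(\Td(X)\,\ch(\cF))$. Multiplying by $\Td(Y)$ gives $\Td(Y)\,\ch(Rf_*\cF)=\cP\alpha$. The class of $\alpha$ has a smooth representative, so $\cP\alpha=\alpha$ in $\H(IY)$ by Proposition~\ref{prop:identity}.
\end{proof}

\end{document}
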